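\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\title{Prescribing the entire Neumann spectrum of a planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which infinite sequences are Neumann spectra of bounded planar domains. We show that there is an absolute constant $\theta$ such that every unbounded sequence $0=\tau_0<\tau_1<\cdots$ whose gaps are eventually at most $\tau_k^{-\theta}$ is the whole spectrum of a bounded, simply connected domain. This extends Colin de Verdi\`ere's prescription of finitely many eigenvalues to infinite sequences. Some bound on the gaps is also necessary, and we obtain a characterization of simple Neumann spectra up to raising all terms to a common power. The obstacle is that each piece of a domain carries infinitely many eigenvalues that cannot be removed. We move them onto the given sequence by attaching small resonators through thin necks, tuned to the poles of the Neumann Green's function, with estimates that are polynomial in the frequency and in the complexity of the domain.
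\end{abstract}

\maketitle

\section{Introduction}

We study the set of sequences that occur as the Neumann spectrum of a bounded planar domain. Our aim is to decide whether an infinite sequence, chosen in advance and subject only to a growth condition, belongs to this set.

For a bounded, connected, open set $\Omega$, the Neumann Laplacian is the operator associated with the form $\int_\Omega|\nabla u|^2$ on $H^1(\Omega)$. When $H^1(\Omega)$ embeds compactly in $L^2(\Omega)$, we list the eigenvalues with multiplicity as $0=\lambda_0(\Omega)<\lambda_1(\Omega)\le\cdots$, and call this sequence the Neumann spectrum of $\Omega$. Colin de Verdi\`ere \cite{CdV} proved that every finite sequence $0=\tau_0<\dots<\tau_N$ is the beginning of such a spectrum. Hempel, Seco and Simon \cite{HSS} realized every closed subset of $[0,\infty)$ containing $0$ as the essential spectrum of a bounded domain. Hempel, Kriecherbauer and Plankensteiner \cite{HKP} prescribed the essential spectrum together with a part of the discrete spectrum; see \cite{BK} for a survey. We know of no earlier result that prescribes a whole discrete spectrum.

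On an interval the corresponding problem is solved: every increasing sequence with the right asymptotics is the spectrum of a Sturm--Liouville operator \cite{PT}. In the plane, the finite constructions work by sending the unwanted eigenvalues above the range of interest, and this cannot be done for an infinite sequence. A domain contains a disc, the disc forces eigenvalues at all high frequencies, and each piece added to correct them brings infinitely many eigenvalues of its own. All of these have to be moved exactly onto the given sequence.

Our tool for moving them comes from the analysis of thin necks. A neck, or a small room at the end of one, adds its own modes to the limiting spectrum \cite{AHH,Arr}. Beck, Canzani and Marzuola \cite{BCM} showed that the part of a neck mode that leaks into an adjacent domain is, to leading order, a Neumann Green's function with pole at the attachment point $p$, and they used this profile to count nodal domains. They keep the frequency of the neck away from the spectrum of the adjacent domain. We instead tune it to an eigenvalue $\nu$ with eigenfunction $\psi$, where the Green's function has a pole with residue $\psi(p)\psi$. If $\psi(p)\ne0$, the two modes split into a pair of eigenvalues, which can be placed at prescribed points on either side of $\nu$.

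The domains will be limits of polygons built from the following pieces.

\begin{defn}[Polygons and resonators]\label{defn:res}
A polygon is a bounded open set whose boundary is a simple closed curve made of finitely many horizontal and vertical edges. Let $p$ be an interior point of an edge, and take coordinates centered at $p$, with $x_1$ along the edge and $x_2$ along the outward normal. The resonator at $p$ with width $b$, height $h$ and pitch $\omega$ is the union of a neck and a room,
\[
N=(-\tfrac w2,\tfrac w2)\times[0,h],\qquad Q=(-\tfrac b2,\tfrac b2)\times(h,2h),\qquad\text{where } w=\omega bh^2 .
\]
Its mass is $m=bh$.
\end{defn}

A small resonator has one eigenvalue near its pitch, and all of its other eigenvalues are very large. Our first theorem says that infinitely many resonators are enough to control the whole spectrum.

\begin{thm}\label{thm:main}
There is an absolute constant $\theta>0$ with the following property. Let $0=\tau_0<\tau_1<\cdots$ be unbounded, and suppose that
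\begin{equation}\label{eq:gap}
\tau_{k+1}-\tau_k\le\tau_k^{-\theta}\quad\text{for all large }k.
\end{equation}
Then there is a bounded, simply connected, open set $\Omega\subset\R^2$, of arbitrarily small diameter, whose Neumann spectrum is $(\tau_k)_{k\ge0}$.
\end{thm}

No lower bound on the gaps is needed, and the sequence need not have any asymptotic law. In particular, finitely many positive eigenvalues of $\Omega$ can be moved, added or deleted while all of the others stay fixed. The boundary cannot be Lipschitz, since \eqref{eq:gap} is incompatible with Weyl's law.

A gap condition of power type cannot be avoided. Combining this fact with Theorem \ref{thm:main} solves the realization problem for simple spectra up to a power.

\begin{thm}\label{thm:power}
For an unbounded sequence $0=\tau_0<\tau_1<\cdots$, the following are equivalent.
\begin{enumerate}
\item[i)] For some $s>0$, the sequence $(\tau_k^s)$ is the Neumann spectrum of a bounded domain in some $\R^d$.
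\item[ii)] For some $\delta>0$, we have $\tau_{k+1}-\tau_k=O(\tau_k^{1-\delta})$.
\item[iii)] For all sufficiently small $s>0$, the sequence $(\tau_k^s)$ is the Neumann spectrum of a bounded, simply connected planar domain.
\end{enumerate}
Given ii), every $s<\delta/(1+\theta)$ is allowed in iii).
\end{thm}

For a smooth domain, the heat trace has an asymptotic expansion whose coefficients are geometric quantities \cite{DH}. Theorem \ref{thm:main} shows how little of this structure survives without regularity.

\begin{cor}\label{cor:zeta}
There is a bounded, simply connected planar domain whose Neumann heat trace equals the Riemann zeta function: $\operatorname{Tr}e^{t\Delta}=\zeta(t)$ for all $t>1$.
\end{cor}

Theorem \ref{thm:power} also shows that one fixed power of the planar Neumann Laplacian reproduces the simple spectra of manifolds of all dimensions.

\begin{cor}\label{cor:universal}
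There is an absolute integer $q$ with the following property. If $M$ is a closed, connected Riemannian manifold with simple spectrum, then there is a bounded, simply connected $\Omega\subset\R^2$ such that the $q$-th power of its Neumann Laplacian has the same spectrum as $M$. The same holds for the sequence $0,2,3,5,7,\dots$ of zero and the primes.
\end{cor}

To prove Theorem \ref{thm:main}, we treat the spectrum in consecutive blocks. In each block, a first set of resonators with random pitches separates the unwanted eigenvalues from each other. Here we borrow Minami's estimate from the theory of random Schr\"odinger operators \cite{Minami}, with the proof of Combes, Germinet and Klein \cite{CGK}. A second set of resonators then replaces each unwanted eigenvalue by two terms of the sequence. Both operations disturb the earlier blocks, which we restore by moving edges. As in \cite{CdV,HKP}, exact values are reached by a topological argument. The essential point is that all constants are polynomial in the complexity of the current polygon, so the induction closes under \eqref{eq:gap}.

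\subsection{The optimal gap condition}

We have not computed $\theta$, and the value given by the proof is large. We also do not treat repeated eigenvalues. Thus Theorem \ref{thm:main} falls short of a characterization with the power $s=1$ fixed. Comparison with the Dirichlet eigenvalues of an inscribed square gives $\lambda_k(\Omega)=O(k)$ for every planar $\Omega$ with discrete spectrum, so no negative $\theta$ is possible. We expect, but cannot prove, that this is the only obstruction on the scale of powers.

\begin{conjecture}
Every unbounded sequence $0=\tau_0<\tau_1<\cdots$ with bounded gaps is the Neumann spectrum of a bounded planar domain.
\end{conjecture}

\subsection{Outline of the paper}

In Section \ref{sec:boundary}, we find points of the boundary at which a given approximate eigenfunction is not small. In Section \ref{sec:approx}, we approximate the spectrum of a polygon with resonators by that of a matrix, and we describe the effect of moving edges. Section \ref{sec:proof} contains the induction and the proofs of the theorems and corollaries. The estimates near the necks, which give the approximation of Section \ref{sec:approx}, are proved in Section \ref{sec:necks}.

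\section{Boundary values of eigenfunctions}\label{sec:boundary}

A resonator can only move an eigenvalue if the eigenfunction is not too small at the attachment point. In this section we show that a suitable point always exists.

Throughout, $X$ is larger than a sufficiently large absolute constant, and $C$ denotes an absolute constant that may change from line to line. We write $f\lesssim g$, or $f=\Oh(g)$, when $|f|\le X^Cg$. We often replace $X$ by a fixed power of itself, which only changes the constants $C$. Norms without subscripts are $L^2$ norms, eigenfunctions are real and normalized, and $|z|$ is the maximum norm of a vector $z$. A list of numbers is $\delta$-separated if any two entries differ by at least $\delta$.

\begin{defn}
A polygon is $X$-regular if its diameter is at most $X$ and any two disjoint edges are at distance at least $1/X$.
\end{defn}

An $X$-regular polygon $P$ has $\Oh(1)$ edges, and each edge is a side of a rectangle of width $1/X$ contained in $P$. If $d\le1/X$ and $p\in\pa P$ is at distance at least $d$ from the vertices, then $P$ meets the disc of radius $d$ about $p$ in a half-disc. We write $v_E$ for the mean of $v$ over a set $E$.

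\begin{lemma}\label{lem:basic}
Let $P$ be $X$-regular.
\begin{enumerate}
\item[1)] $P$ has $\Oh(1)$ eigenvalues in $[0,3X]$.
\item[2)] $\norm{v}_{L^4(\pa P)}\lesssim\norm{v}_{H^1(P)}$.
\item[3)] If $\psi$ is an eigenfunction with eigenvalue at most $3X$, and $p$ and $d$ are as above, then $|\psi(p)|+|\nabla\psi(p)|\le Cd^{-2}$.
\item[4)] Let $R$ be a rectangle with sides at most $1$ and of ratio at most $X^2$. Let $\sigma$ be a segment in a side of $R$, of length at least $e^{-4X}$ and no longer than the shorter side. Then $|v_\sigma-v_R|\lesssim\norm{\nabla v}_{L^2(R)}$.
\end{enumerate}
\end{lemma}

The next proposition is a crude relative, valid for polygons, of the lower bounds on Neumann boundary values in \cite{BHT}.

\begin{prop}\label{prop:observe}
There is an absolute constant $C_1$ with the following property. Let $P$ be $X$-regular, and let $u$ be a linear combination of eigenfunctions with eigenvalues at most $3X$. Suppose that $\norm u=1$ and $\norm{(\Delta+\lambda)u}\le X^{-C_1}$ for some $\lambda\in[1,3X]$. Then $|u|\ge X^{-C_1}$ on a segment of $\pa P$ of length $X^{-C_1}$, at distance at least $X^{-C_1}$ from the vertices.
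\end{prop}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
The lines containing the edges cut $P$ into $\Oh(1)$ rectangles with sides at most $X$, and Neumann bracketing gives 1). The trace inequality on the rectangle adjacent to each edge gives 2). Even reflection across the edge and interior estimates give 3).

For 4), take a nested chain of $O(X)$ squares in $R$, with side lengths growing by a factor of at most $2$. The first has $\sigma$ as a side, and the last is as large as possible. By scale invariance, $v_\sigma$ and the mean over the first square differ by at most $C\norm{\nabla v}_{L^2(R)}$, and so do the means over consecutive squares. The Poincar\'e inequality on $R$ compares the last mean with $v_R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:observe}]
Extend $u$ by zero, and let $\phi$ be its convolution with the fundamental solution $\frac14Y_0(\sqrt\lambda|x|)$ of $\Delta+\lambda$. This kernel is bounded by $C(1+|\log|x||)$. Young's inequality and interior regularity therefore show that $\phi$ has $H^2$ norm $\Oh(1)$ on the unit neighborhood of $P$. In particular, $\norm{\pa_n\phi}_{L^2(\pa P)}\lesssim1$. Since $u$ satisfies the Neumann condition, Green's formula gives
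\[
1=\int_Pu\,(\Delta+\lambda)\phi=\int_P\phi\,(\Delta+\lambda)u+\int_{\pa P}u\,\pa_n\phi .
\]
For $C_1$ large, the first term on the right is at most $1/2$, and so $\norm u_{L^2(\pa P)}\ge X^{-C}$.

By 2) of Lemma \ref{lem:basic}, the part of $\pa P$ within $d$ of the vertices contributes $\Oh(d^{1/2})$ to $\int_{\pa P}u^2$. Taking $d$ to be a suitable negative power of $X$, we find a boundary point at distance at least $d$ from the vertices where $|u|\ge X^{-C}$. By 1) and 3) of the same lemma, $|\nabla u|\lesssim1$ on the boundary within $d/2$ of this point. This gives the segment.
\end{proof}

\section{An approximation to the eigenvalues}\label{sec:approx}

This section describes how the spectrum responds to our two operations, attaching resonators and moving edges. From now on,
\[
e^{-X}\le\eps\le X^{-A},
\]
where $A$ is a sufficiently large absolute constant. The constants $C$ never depend on $A$ or on $\eps$.

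\begin{defn}\label{defn:admissible}
A system of resonators on an $X$-regular polygon $P$ is admissible at scale $\eps$ if the attachment points $p_i$ are at distance at least $1/X$ from each other and from the vertices, and
\[
X^{-1}\le\omega_i\le X,\qquad X^{-1}\eps\le b_i,h_i\le X\eps .
\]
We write $P'$ for the union of $P$ and the resonators.
\end{defn}

There are $\Oh(1)$ resonators in such a system. Their necks have widths $w_i\ge X^{-4}\eps^3$, so $P'$ is an $\eps^{-7/2}$-regular polygon.

Let $\nu_j$ be the eigenvalues of $P$ in $[0,3X]$, with orthonormal eigenfunctions $\psi_j$. Define the symmetric matrix
\begin{equation}\label{eq:K}
K=\begin{pmatrix}\operatorname{diag}(\nu_j)&E\\E^T&\operatorname{diag}(\omega_i)\end{pmatrix},
\qquad E_{ji}=-\omega_i\sqrt{m_i}\,\psi_j(p_i)=\Oh(\eps).
\end{equation}
If $(u,v)$ is an eigenvector of $K$ with eigenvalue $\lambda\notin\{\nu_j\}$, then
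\[
\sum_ju_j\psi_j=\sum_i\omega_i\sqrt{m_i}\,v_i\sum_j\frac{\psi_j(p_i)\psi_j}{\nu_j-\lambda}.
\]
This is the Green's function profile of \cite{BCM}, truncated at a finite frequency. The matrix form remains meaningful when $\lambda$ reaches a pole. We number the eigenvalues $\lambda_k(K)$ from $0$, and set $\lambda_k(K)=\infty$ once they are exhausted.

\begin{prop}\label{prop:approx}
For an admissible system, the following hold.
\begin{enumerate}
\item[1)] For every $k$, we have $\min\{\lambda_k(P'),2X\}=\min\{\lambda_k(K),2X\}+\Oh(\eps^2)$.
\item[2)] Let $I\subset(0,X]$ be an interval whose endpoints are at distance at least $1/X$ from the diagonal entries of $K$. Let $K_I$ be the principal submatrix on the indices whose diagonal entries lie in $I$. Then the eigenvalues of $P'$ in $I$ and the eigenvalues of $K_I$ are equal in number and, listed in order, differ by $\Oh(\eps^2)$.
\end{enumerate}
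\end{prop}

To pass to the limit, we will also need to know that resonators of high pitch carry little of the mass of a function with bounded energy.

\begin{prop}\label{prop:tail}
For an admissible system with all pitches at least $\omega$, and for $v\in H^1(P')$,
\[
\norm v^2_{L^2(P'\setminus P)}\le2\omega^{-1}\norm{\nabla v}^2_{L^2(P'\setminus P)}+\Oh(\eps^2)\norm v^2_{H^1(P')}.
\]
\end{prop}

Both propositions are proved in Section \ref{sec:necks}. We now turn to the second operation.

\begin{defn}
A control for a polygon $P$ is a Lipschitz vector field $V$ on $\R^2$ whose normal component is constant on each edge. If $\Lip V\le1/2$, we set $P_V=(\mathrm{Id}+V)P$.
\end{defn}

The map $\mathrm{Id}+V$ is a bi-Lipschitz homeomorphism of the plane that sends each edge to a parallel segment. Hence $P_V$ is a polygon, it depends only on the normal components of $V$, and it is $2X$-regular if $P$ is $X$-regular. In the following lemma, the constants do not depend on the polygon.

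\begin{lemma}\label{lem:deform}
Let $P$ be a polygon and $z\mapsto V_z$ a linear family of controls.
\begin{enumerate}
\item[1)] $|\lambda_k(P_V)-\lambda_k(P)|\le C(\Lip V)\lambda_k(P)$ for every control with $\Lip V\le1/2$.
\item[2)] Suppose that a group of one or two consecutive eigenvalues in $(0,X]$ is at distance at least $1/X$ from all the others. Then the sum and product of the corresponding eigenvalues of $P_{V_z}$ extend holomorphically to the complex $z$ with $\Lip V_z<X^{-4}$, and are $\Oh(1)$ there. For a single eigenvalue and real $z$ in this set, the eigenfunctions satisfy $\norm{\psi_z\circ(\mathrm{Id}+V_z)-\psi}_{H^1(P)}\lesssim\Lip V_z$ for a suitable choice of sign.
\end{enumerate}
\end{lemma}

\begin{proof}
Pull back the energy and the $L^2$ form of $P_V$ to forms $a_V$ and $\mu_V$ on $H^1(P)$. Their coefficients are rational in $DV$, and differ from those of $a_0$ and $\mu_0$ by at most $C\Lip V$. The min-max principle gives 1).

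For 2), let $\Gamma$ be the boundary of the complex $\frac1{2X}$-neighborhood of the group. For $\lambda\in\Gamma$, the inverse of $a_0-\lambda\mu_0:H^1\to(H^1)^*$ has norm $\sup_k(1+\lambda_k)/|\lambda_k-\lambda|\le CX^2$. The perturbation has norm at most $CX\Lip V$, so $a_V-\lambda\mu_V$ can be inverted by a Neumann series. Hence the operators
\[
-\frac1{2\pi i}\oint_\Gamma\lambda^j(a_V-\lambda\mu_V)^{-1}\mu_V\,d\lambda,\qquad j=0,1,2,
\]
are holomorphic in $z$ and change by $\Oh(\Lip V)$. The first is the Riesz projection of the group, and the traces of the other two are the power sums of its eigenvalues \cite[Chapter VII]{Kato}.
\end{proof}

\section{Construction of the domain}\label{sec:proof}

In this section we prove Theorems \ref{thm:main} and \ref{thm:power}. The induction carries two pieces of information: some eigenvalues already have their final values, and small errors in these values can be repaired.

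\begin{defn}\label{defn:tuned}
Let $S=\{\sigma_1<\dots<\sigma_N\}\subset(0,X]$, possibly empty. An $X$-regular polygon $P$ is $X$-tuned to $S$ if
\begin{enumerate}
\item[i)] $\lambda_k(P)=\sigma_k$ for $1\le k\le N$, and the list $\lambda_0(P),\dots,\lambda_{N+1}(P)$ is $1/X$-separated;
\item[ii)] there is a linear family of controls $W_y$, $y\in\R^N$, with $\Lip W_y\le X|y|$ and $\frac{d}{dt}\lambda_k(P_{tW_y})|_{t=0}=y_k$ for $1\le k\le N$.
\end{enumerate}
We call the eigenvalues $\lambda_k(P)$ with $k>N$ free.
\end{defn}

\begin{defn}
We call $P^+$ a $(\delta,\omega)$-modification of $P$ if $P^+=P'_V$, where $P'\supset P$ is a polygon with $\diam P'\le\diam P+\delta$, the control $V$ has $\Lip V\le\delta$, and
\begin{equation}\label{eq:mod}
\norm v^2_{L^2(P'\setminus P)}\le2\omega^{-1}\norm{\nabla v}^2_{L^2(P'\setminus P)}+\delta\norm v^2_{H^1(P')}\quad\text{for }v\in H^1(P').
\end{equation}
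\end{defn}

The first step of the induction separates the free eigenvalues in a block.

\begin{lemma}\label{lem:separate}
There is an absolute constant $B_1\ge2$ with the following property. Let $P$ be $X$-tuned to $S$, with free eigenvalues at least $\Lambda$, where $3\le\Lambda\le X$. Then there are $L\in(X,X+1)$ and a $(1/X,\Lambda)$-modification $P^+$ of $P$ such that:
\begin{enumerate}
\item[1)] $P^+$ is $X^{B_1}$-tuned to $S$, with free eigenvalues at least $\Lambda-\frac12$;
\item[2)] the eigenvalues of $P^+$ below $L$, listed with multiplicity, are $X^{-B_1}$-separated, and $L$ is at distance at least $X^{-B_1}$ from the spectrum of $P^+$.
\end{enumerate}
\end{lemma}

The second step moves the separated eigenvalues into a given set $\T$. At the same time it inserts a set $S'$ of new eigenvalues.

\begin{lemma}\label{lem:tune}
There is an absolute constant $B_2\ge2$ with the following property. Let $P$ be $X$-tuned to $S$, let $L\le X$, and let $\F$ be the list of free eigenvalues below $L$. Suppose that:
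\begin{enumerate}
\item[a)] $S,S'\subset(0,L)$ and $\F\subset[2,L)$, the list formed by $0$, $S$, $S'$, $\F$ and $L$ is $1/X$-separated, and $P$ has no eigenvalue in $[L,L+1/X)$;
\item[b)] the set $\T$ meets every interval of length $X^{-B_2}$ contained in the $\frac12$-neighborhood of $\F$.
\end{enumerate}
Let $\omega>0$ be a lower bound for $S'$ and for $\F-\frac12$. Then $P$ has a $(1/X,\omega)$-modification that is $X^{B_2}$-tuned to a set $S^+$ with
\[
S\cup S'\subset S^+\subset S\cup S'\cup\T,
\]
and whose free eigenvalues exceed $L$.
\end{lemma}

We first deduce the theorems from these two lemmas, and prove the lemmas afterwards.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $B=B_1B_2$, $\theta=B^2+1$ and $\T=\{\tau_k:k\ge1\}$. For a large $X_0$, let
\[
X_n=X_0^{B^n},\qquad\Lambda_n=X_n^{1/B}.
\]
By \eqref{eq:gap}, if $X_0$ is large enough then, for every $n$, the set $\T$ meets each interval of length $X_n^{-B}=\Lambda_n^{-B^2}$ in $[\Lambda_n-1,\infty)$.

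Terms of the sequence that are very close to their neighbors will be inserted late. Let $k_n$ be the largest $k\ge0$ such that $\tau_k\le\Lambda_n-1$ and each of $\tau_1,\dots,\tau_k$ is at distance at least $1/X_n$ from every other term. Then $k_n$ is nondecreasing and tends to infinity. Put $k_{-1}=0$.

We construct polygons $P_{2n}$ that are $X_n$-tuned to sets $S_n\subset\T$, where $S_n\supset\{\tau_1,\dots,\tau_{k_{n-1}}\}$ and the free eigenvalues are at least $\Lambda_n$. We start from a square $P_0$ of side $1/X_0$, with $S_0=\emptyset$. Given $P_{2n}$, Lemma \ref{lem:separate} with $X=X_n$ and $\Lambda=\Lambda_n$ produces $P_{2n+1}$ and $L$. We then apply Lemma \ref{lem:tune} with
\[
X=X_n^{B_1},\qquad S'=\{\tau_1,\dots,\tau_{k_n}\}\setminus S_n .
\]
Its hypothesis a) follows from Lemma \ref{lem:separate} and the choice of $k_n$, and b) follows from the choice of $\theta$. The resulting polygon $P_{2n+2}$ is $X_{n+1}$-tuned, and its free eigenvalues exceed $L>X_n=\Lambda_{n+1}$. This completes the induction. Since $\{\tau_1,\dots,\tau_{k_n}\}\subset S_{n+1}\subset\T$, we have
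\begin{equation}\label{eq:stable}
\lambda_k(P_{2n+2})=\tau_k\quad\text{for }k\le k_n .
\end{equation}
Both steps are $(1/X_n,\min\{\tau_{k_{n-1}+1},\Lambda_n-1\})$-modifications. Thus each $P_{l+1}$ is a $(\delta_l,\omega^{(l)})$-modification of $P_l$, where $\sum_l\delta_l\le4/X_0$ and $\omega^{(l)}\to\infty$.

We now pass to the limit. Write $P_{l+1}=\Phi_l(P_l')$ with $\Phi_l=\mathrm{Id}+V_l$. After translating the polygons, we may assume that $V_l(0)=0$. As $j\to\infty$, the maps $\Phi_j\circ\dots\circ\Phi_l$ converge locally uniformly to a bi-Lipschitz homeomorphism $\Psi_l$. The bi-Lipschitz constant of $\Psi_l$ tends to $1$ as $l\to\infty$, and $\Psi_l=\Psi_{l+1}\circ\Phi_l$. The sets $\Omega_l=\Psi_l(P_l)$ increase, because $\Omega_{l+1}=\Psi_l(P_l')$. Their union $\Omega=\Omega_\infty$ is therefore open and simply connected, and its diameter is at most $C/X_0$. By \eqref{eq:stable}, $\lambda_k(\Omega_{2n})\to\tau_k$ for each $k$.

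Transport \eqref{eq:mod} by $\Psi_l$ and sum over consecutive steps. The gradient terms are taken over disjoint sets, so we obtain numbers $\eta_l\to0$ such that
\begin{equation}\label{eq:tail}
\norm v^2_{L^2(\Omega_j\setminus\Omega_l)}\le\eta_l\norm v^2_{H^1(\Omega_j)}\quad\text{for }l<j\le\infty .
\end{equation}
Together with Rellich's theorem on each $\Omega_l$, this shows that $H^1(\Omega)$ embeds compactly in $L^2(\Omega)$.

Restricting the first $k+1$ eigenfunctions of $\Omega$ to $\Omega_{2n}$ and using \eqref{eq:tail} gives
\[
\lambda_k(\Omega_{2n})\le\frac{\lambda_k(\Omega)}{1-\eta_{2n}(1+\lambda_k(\Omega))}
\]
for large $n$. Hence $\tau_k\le\lambda_k(\Omega)$. Conversely, take the first $k+1$ eigenfunctions of $\Omega_{2n}$. Along a subsequence, they converge weakly in $H^1(\Omega_l)$ and strongly in $L^2(\Omega_l)$ for every $l$. The limits lie in $H^1(\Omega)$ and, by \eqref{eq:tail}, are orthonormal. By lower semicontinuity, every unit vector in their span has energy at most $\tau_k$. Hence $\lambda_k(\Omega)\le\tau_k$.
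\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
Write $\sigma_k=\tau_k^s$. Assume i), and fix a nonzero $\chi\in C_c^\infty(\Omega)$. The function $u=\chi e^{i\sqrt\lambda x_1}$ satisfies $\norm{(\Delta+\lambda)u}\le C_\chi(1+\sqrt\lambda)\norm u$. Every $\lambda\ge0$ is therefore within $C_\chi(1+\sqrt\lambda)$ of the spectrum. Taking $\lambda$ at the midpoint of a gap gives $\sigma_{k+1}/\sigma_k=1+O(\sigma_k^{-1/2})$, which implies ii) with $\delta=s/2$.

If ii) holds, then $\sigma_{k+1}-\sigma_k=O(\sigma_k^{1-\delta/s})$. For $s<\delta/(1+\theta)$, the sequence $(\sigma_k)$ satisfies \eqref{eq:gap}, and Theorem \ref{thm:main} gives iii). Clearly iii) implies i).
\end{proof}

The proofs of Lemmas \ref{lem:separate} and \ref{lem:tune} end in the same way, by converting approximate eigenvalues into exact ones while retaining control over them. We isolate this argument first.

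\begin{lemma}\label{lem:correct}
Let $P'$ be a polygon and $z\mapsto V_z$ a linear family of controls, where $z\in\R^N$, $N\lesssim1$ and $\Lip V_z\lesssim\eps^{1/4}|z|$. Let $0<\sigma_1<\dots<\sigma_N\le X$ be divided into groups of one or two consecutive numbers. Suppose that the groups are at distance at least $X^{-C}$ from each other, from $0$ and from $\lambda_{N+1}(P')$, and that the difference within each pair lies in $[2\eps,4\eps]$. Let $\rho_k\in\{\eps^{3/2},\eps^{5/4}\}$, with $\rho_k=\eps^{5/4}$ on the pairs. Suppose that
\begin{equation}\label{eq:linear}
\lambda_k(P'_{V_z})=\sigma_k+\rho_k\big(z_k+\Oh(\eps^{1/4})\big)\quad\text{for }|z|\le1,\ 1\le k\le N.
\end{equation}
Then, for some $|z^*|\le1$, the polygon $P^+=P'_{V_{z^*}}$ has $\lambda_k(P^+)=\sigma_k$ for $1\le k\le N$, and satisfies ii) of Definition \ref{defn:tuned} with $\eps^{-2}$ in place of $X$.
\end{lemma}

\begin{proof}
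Let $G_k(z)=(\lambda_k(P'_{V_z})-\sigma_k)/\rho_k$. Brouwer's theorem, applied to $z-G(z)$, gives $z^*=\Oh(\eps^{1/4})$ with $G(z^*)=0$. We claim that
\begin{equation}\label{eq:DG}
DG(z^*)=\mathrm{Id}+\Oh(\eps^{1/5}).
\end{equation}

We use the following fact. Suppose that $g$ is holomorphic and $\Oh(1)$ on the unit disc, and is $\Oh(\eta)$ on $(-1,1)$, where $\eps^3\le\eta\le\eps$. Then
\begin{equation}\label{eq:interp}
g'(0)\lesssim\eta^{0.99}\le\eps^{-0.03}\eta .
\end{equation}
Indeed, with $t=\eta^{1/100}$, the Taylor polynomial of $g$ of degree $99$ is $\Oh(\eta)$ on $[-t,t]$, and Markov's inequality bounds its derivative by $\Oh(\eta/t)$.

Put $\ell_k(z)=\sigma_k+\rho_kz_k$ and $\lambda_k(z)=\lambda_k(P'_{V_z})$. We apply \eqref{eq:interp} on the discs of radius $1/2$ through $z^*$ in the coordinate directions, writing $\pa$ for any one partial derivative at $z^*$. Lemma \ref{lem:deform} provides the holomorphic extensions. For a single eigenvalue, taking $g=\lambda_k-\ell_k$ and $\eta=\eps^{1/4}\rho_k$ gives $\pa(\lambda_k-\ell_k)\lesssim\eps^{0.22}\rho_k$.

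For a pair $\lambda_-<\lambda_+$, we take the two functions
\[
(\lambda_++\lambda_-)-(\ell_++\ell_-),\qquad(\lambda_+-\lambda_-)^2-(\ell_+-\ell_-)^2 .
\]
For real $z$ they are $\Oh(\eps^{3/2})$ and $\Oh(\eps^{5/2})$, so their derivatives are $\Oh(\eps^{1.47})$ and $\Oh(\eps^{2.47})$. At $z^*$ we have $\lambda_+-\lambda_-\ge2\eps$ and $\ell_\pm=\lambda_\pm+\Oh(\eps^{3/2})$. It follows that $\pa(\lambda_\pm-\ell_\pm)\lesssim\eps^{1.47}=\eps^{0.22}\rho_k$. This proves \eqref{eq:DG}.

Finally, for $y\in\R^N$, let $\xi=DG(z^*)^{-1}(y_k/\rho_k)_k$ and $W_y^+=V_\xi\circ(\mathrm{Id}+V_{z^*})^{-1}$. This is a control for $P^+$, with $\Lip W^+_y\lesssim\eps^{-5/4}|y|$. Since $P^+_{tW^+_y}=P'_{V_{z^*+t\xi}}$, it has the required derivatives.
\end{proof}

We also need to transfer the controls $W_y$ of a tuned polygon $P$ to the polygon $P'$ obtained by attaching an admissible system. Let $\chi_i$ equal $1$ within $\sqrt\eps$ of $p_i$ and $0$ beyond $2\sqrt\eps$, with $\Lip\chi_i\le\eps^{-1/2}$. Set
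\[
W'_y=W_y+\sum_i\chi_i\,\big(W_y(p_i)-W_y\big).
\]
This field has $\Lip W'_y\le C\Lip W_y$, and it has the same normal components as $W_y$ on the edges of $P$. It is constant on each resonator. Hence it is a control for $P'$, and $P'_{W'_y}$ is $P_{W_y}$ with the same resonators attached at the points $p_i+W_y(p_i)$. By Lemma \ref{lem:deform} and Cauchy's estimate,
\begin{equation}\label{eq:old}
\lambda_k(P_{W_y})=\sigma_k+y_k+\Oh(\eps^3)\quad\text{for }|y|\le\eps^{3/2},\ 1\le k\le N .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:separate}]
Let $\eps=X^{-A}$. By Lemma \ref{lem:basic}, there is $L\in(X,X+1)$ at distance at least $X^{-C}$ from the spectrum. Let $\nu_1,\dots,\nu_r$ now denote the free eigenvalues below $L$, with eigenfunctions $\psi_j$. If there are none, we take $P^+=P$.

Choose disjoint sets $Z_1,\dots,Z_r\subset\pa P$, each of which meets every segment of the kind described in Proposition \ref{prop:observe}. Since $r\lesssim1$, we can keep all of their points at distance $X^{-C}$ from each other and from the vertices. At each $p_i\in Z_j$, attach a resonator with $b_i=h_i=\eps$ and pitch $\omega_i$ uniformly distributed in $[\nu_j,\nu_j+\eps]$. The pitches are chosen independently. After replacing $X$ by a fixed power, the system is admissible.

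By Proposition \ref{prop:approx}, the eigenvalues of $P'$ below $L$, other than the first $N+1$, agree up to $\Oh(\eps^2)$ with those of the submatrix of \eqref{eq:K} on $\nu_1,\dots,\nu_r$ and all the pitches. For $p_i\in Z_j$, replace $\omega_i$ by $\nu_j$ in the off-diagonal entries, at a further cost of $\Oh(\eps^2)$. The matrix then has the form
\[
H(\omega)=H_0+\sum_i\omega_ie_ie_i^T,
\]
where $H_0$ is not random and $e_i$ is the coordinate vector of the $i$-th resonator.

We claim that every unit eigenvector $(u,v)$ of $H(\omega)$ satisfies
\begin{equation}\label{eq:weight}
\sum_iv_i^2\ge X^{-C}.
\end{equation}
Its eigenvalue $\lambda$ is within $\Oh(\eps)$ of some $\nu_j$. Identify $u$ with the function $\sum_lu_l\psi_l$; we may assume that $\norm u\ge1/2$. The first $r$ rows of the eigenvalue equation give $\norm{(\Delta+\lambda)u}\lesssim\eps$. By Proposition \ref{prop:observe}, there is then a point $p_i\in Z_j$ with $|u(p_i)|\ge X^{-C}$. The corresponding row gives
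\[
\nu_j\eps\,|u(p_i)|=|\omega_i-\lambda|\,|v_i|\lesssim\eps|v_i|,
\]
which proves \eqref{eq:weight}.

We now follow \cite{CGK}. For an interval $J$, let $n_J(\omega)$ be the number of eigenvalues of $H(\omega)$ in $J$, and let $q_i=\langle e_i,\mathbf 1_J(H(\omega))e_i\rangle$. As functions of $\omega_i$, the eigenvalues are nondecreasing, and $q_i$ is almost everywhere the sum of the derivatives of those that lie in $J$. By interlacing, their ranges have disjoint interiors. The average of $q_i$ over $\omega_i$ is therefore at most $|J|/\eps$. By \eqref{eq:weight}, we have $n_J\lesssim\sum_iq_i$, and so $\mathbb E\,n_J\lesssim|J|/\eps$.

Let $\omega^i$ be $\omega$ with its $i$-th coordinate replaced by an independent copy. A perturbation of rank one changes $n_J$ by at most one, so $n_J(\omega)-1\le n_J(\omega^i)$. Averaging first over $\omega_i$, we get
\[
\mathbb E\big[n_J(n_J-1)\big]\lesssim\sum_i\mathbb E\big[q_i(\omega)\,n_J(\omega^i)\big]\lesssim(|J|/\eps)^2 .
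\]
All eigenvalues lie within $\Oh(\eps)$ of the $\nu_j$. For $g\le\eps$, there are $\Oh(\eps/g)$ fixed intervals of length $2g$ such that any two eigenvalues at distance less than $g$ lie in one of them. Such a pair of eigenvalues therefore occurs with probability $\Oh(g/\eps)$. Taking $g=X^{-C}\eps$ with $C$ large, we fix pitches for which the eigenvalues of $H(\omega)$ are $g$-separated.

It remains to restore $S$. Put $V_z=W'_y$ with $y=\eps^{3/2}z$. The pitches exceed $\sigma_N$ by at least $1/X$. Hence Proposition \ref{prop:approx}, applied to $P_{W_y}$, and \eqref{eq:old} give \eqref{eq:linear} with $\rho_k=\eps^{3/2}$. Let $P^+$ be given by Lemma \ref{lem:correct}. Since $\Lip V_{z^*}\lesssim\eps^{3/2}$, the eigenvalues below $2X$ move by $\Oh(\eps^{3/2})$, which is less than $g/10$. The free eigenvalues below $L$ are thus still $g/2$-separated. They lie within $\Oh(\eps)$ of the $\nu_j$, and the spectrum stays at distance $X^{-C}$ from $L$. The polygon $P^+$ is $\eps^{-4}$-regular, and Proposition \ref{prop:tail} gives \eqref{eq:mod}. The lemma follows with $B_1=4A$.
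\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tune}]
Let $\eps=X^{-A}$ and $B_2=4A$. For each $\nu\in\F$, with eigenfunction $\psi$, choose
\[
\tau^-\in\T\cap[\nu-2\eps,\nu-\eps],\qquad\tau^+\in\T\cap[\nu+\eps,\nu+2\eps].
\]
Define
\[
\omega_\nu=\tau^++\tau^--\nu,\qquad c=\sqrt{(\tau^+-\nu)(\nu-\tau^-)}\in[\eps,2\eps].
\]
Comparing traces and determinants shows that
\begin{equation}\label{eq:two}
\begin{pmatrix}\nu&c\\c&\omega_\nu\end{pmatrix}\quad\text{has eigenvalues }\tau^-\text{ and }\tau^+ .
\end{equation}
By Proposition \ref{prop:observe}, there is a boundary segment on which $|\psi|\ge X^{-C}$. At a point $p$ of this segment, attach the resonator with pitch $\omega_\nu$, height $\eps$, and mass determined by $\omega_\nu\sqrt m\,|\psi(p)|=c$. For each element of $S'$, attach a resonator with that pitch and with $b=h=\eps$. There are $\Oh(1)$ resonators, so the attachment points can be kept at distance $X^{-C}$ from each other and from the vertices. After replacing $X$ by a fixed power, the system is admissible. Let $S^+$ consist of $S$, $S'$ and all the numbers $\tau^\pm$.

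In the coordinates of Definition \ref{defn:res} at $p_i$, the field
\[
U_i=\chi_i\cdot\big(\alpha_ix_1,\ \beta_i\max\{x_2,0\}\big)
\]
is a control for $P'$, with $\Lip U_i\le C(|\alpha_i|+|\beta_i|)$. Its normal components on the edges of $P$ vanish. It multiplies the pitch of the resonator by $(1+\beta_i)^{-2}$, and its mass by $(1+\alpha_i)(1+\beta_i)$.

For $z$ indexed by $S^+$, we set $V_z=W'_y+\sum_iU_i$, with the following linear choices.
\begin{enumerate}
\item[i)] The vector $y$ consists of the coordinates of $z$ indexed by $S$, multiplied by $\eps^{3/2}$.
\item[ii)] For a resonator with pitch $\omega_i\in S'$ and coordinate $z_i$, we take $\alpha_i=0$ and $-2\omega_i\beta_i=\eps^{5/4}z_i$.
\item[iii)] For $\nu\in\F$, let $(\cos\phi,\sin\phi)$ be the eigenvector of \eqref{eq:two} for $\tau^+$, and let $z^\pm$ be the coordinates indexed by $\tau^\pm$. Define $\dot c$ and $\dot\omega$ by
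\begin{equation}\label{eq:first}
\dot c\sin2\phi+\dot\omega\sin^2\phi=\eps^{5/4}z^+,\qquad-\dot c\sin2\phi+\dot\omega\cos^2\phi=\eps^{5/4}z^- .
\end{equation}
The determinant of this system is $\sin2\phi=2c/(\tau^+-\tau^-)\ge1/2$. We take $\alpha=2\dot c/c$ and $\beta=-\dot\omega/(2\omega_\nu)$.
\end{enumerate}
Then $\Lip V_z\lesssim\eps^{1/4}|z|$.

To verify \eqref{eq:linear}, apply Proposition \ref{prop:approx} to $P_{W_y}$ with the deformed resonators, on an interval of length $X^{-C}$ around each group. For an element of $S$, the matrix $K_I$ has size one, and \eqref{eq:old} gives \eqref{eq:linear} with $\rho_k=\eps^{3/2}$. For an element of $S'$, it has size one and entry $\omega_i+\eps^{5/4}z_i+\Oh(\eps^{5/2})$. This gives \eqref{eq:linear} with $\rho_k=\eps^{5/4}$.

Now let $\nu\in\F$. By Lemma \ref{lem:deform}, the corresponding eigenvalue of $P_{W_y}$ is $\nu+\Oh(\eps^{3/2})$. Its eigenfunction $\psi_y$, pulled back by $\mathrm{Id}+W'_y$, differs from $\psi$ by $\Oh(\eps^{3/2})$ in $H^1(P)$. Average over a boundary segment of length $\eps^2$ centered at $p$, and use 3) and 4) of Lemma \ref{lem:basic}. This gives
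\[
\psi_y(p+W_y(p))=\psi(p)+\Oh(\eps^{3/2}).
\]
Up to sign, the off-diagonal entry of $K_I$ is therefore
\[
c\,(1+\alpha)^{1/2}(1+\beta)^{-3/2}\big(1+\Oh(\eps^{3/2})\big)=c+\dot c+\Oh(\eps^{3/2}).
\]
Its diagonal entries are $\nu+\Oh(\eps^{3/2})$ and $\omega_\nu+\dot\omega+\Oh(\eps^{5/2})$. The left sides of \eqref{eq:first} are the first-order changes of the eigenvalues of \eqref{eq:two} under the perturbation $(\dot c,\dot\omega)$. This perturbation has size $\Oh(\eps^{5/4})$ and the gap is at least $2\eps$, so the remainder is $\Oh(\eps^{3/2})$. The two eigenvalues are thus $\tau^\pm+\eps^{5/4}z^\pm+\Oh(\eps^{3/2})$, as required in \eqref{eq:linear}.

By 1) of Proposition \ref{prop:approx}, these are all of the positive eigenvalues below $L$, and the next eigenvalue of $P'$ is at least $L+1/(2X)$. Lemma \ref{lem:correct} now gives a polygon $P^+$ whose first positive eigenvalues are exactly $S^+$. By Lemma \ref{lem:deform}, its other positive eigenvalues still exceed $L$. It is $\eps^{-4}$-regular, and hence $\eps^{-4}$-tuned to $S^+$. Finally, every pitch is at least $\omega$, so Proposition \ref{prop:tail} gives \eqref{eq:mod}.
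\end{proof}

The two corollaries follow by checking the gap conditions.

\begin{proof}[Proof of Corollary \ref{cor:zeta}]
The sequence $\tau_k=\log(k+1)$ has $\tau_{k+1}-\tau_k\le e^{-\tau_k}$, so Theorem \ref{thm:main} applies. The heat trace is $\sum_{k\ge0}(k+1)^{-t}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:universal}]
On a closed manifold of dimension $d$, the number of eigenvalues below $\lambda$ is $c\lambda^{d/2}+O(\lambda^{(d-1)/2})$ with $c>0$ \cite{Hor}. The gaps are therefore $O(\lambda^{1/2})$. The gap following a prime $p$ is $O(p^{3/4})$ \cite{Ingham}. In both cases, ii) of Theorem \ref{thm:power} holds with $\delta=1/4$, and any integer $q>4(1+\theta)$ will do.
\end{proof}

\section{Estimates near the necks}\label{sec:necks}

It remains to prove Propositions \ref{prop:approx} and \ref{prop:tail}. We use the Rayleigh--Ritz method, since a matched expansion as in \cite{BCM} would not directly give constants that are polynomial in $X$. The logarithmic singularity of the Green's function enters only through 4) of Lemma \ref{lem:basic}.

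Write $a(u,v)=\int_{P'}\nabla u\cdot\nabla v$ and $\norm v_1=\norm v_{H^1(P')}$. For the $i$-th resonator, let $v_i^0$ and $v_i^1$ be the means of $v$ over the ends $x_2=0$ and $x_2=h_i$ of the neck $N_i$. Let $\bar v_i$ be the mean of $v$ over the room $Q_i$. Applying 4) of Lemma \ref{lem:basic} to the room, and to a square of side $1/(2X)$ in $P$, we get
\begin{equation}\label{eq:means}
|v_i^0|+|v_i^1-\bar v_i|\lesssim\norm v_1 .
\end{equation}
Integrating across the neck and then along it gives $\norm{v-v_i^0}_{L^2(N_i)}\le2h_i\norm{\nabla v}_{L^2(N_i)}$. The neck has area $\Oh(\eps^4)$. Together with the Poincar\'e inequality on the room, this yields
\begin{equation}\label{eq:poincare}
\norm v_{L^2(N_i)}+\norm{v-\bar v_i}_{L^2(Q_i)}\lesssim\eps\norm v_1 .
\end{equation}
We also have the identities
\begin{equation}\label{eq:flux}
v_i^1-v_i^0=\frac1{w_i}\int_{N_i}\pa_{x_2}v,\qquad\frac{w_i}{h_i}=\omega_im_i .
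\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
By \eqref{eq:flux} and the Cauchy--Schwarz inequality,
\[
\sqrt{m_i}\,|v_i^1-v_i^0|\le\omega_i^{-1/2}\norm{\nabla v}_{L^2(N_i)}.
\]
Since $\sqrt{m_i}\lesssim\eps$, the estimates \eqref{eq:means} and \eqref{eq:poincare} give
\[
\norm v_{L^2(N_i\cup Q_i)}\le\sqrt{m_i}\,|\bar v_i|+\Oh(\eps)\norm v_1\le\omega_i^{-1/2}\norm{\nabla v}_{L^2(N_i)}+\Oh(\eps)\norm v_1 .
\]
Squaring and summing over the $\Oh(1)$ resonators proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Let $\gamma_i$ equal $m_i^{-1/2}\min\{x_2/h_i,1\}$ on the $i$-th resonator and $0$ elsewhere. Extend each $\psi_j$ to a function $\tilde\psi_j$ that equals $\psi_j(x_1,0)(1-x_2/h_i)$ on $N_i$ and $0$ on $Q_i$. Let $Y\subset H^1(P')$ be the span of these $\Oh(1)$ functions. By 3) of Lemma \ref{lem:basic} and direct computation,
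\[
\norm{\gamma_i}_{L^2(N_i)}\lesssim\eps,\qquad\norm{\tilde\psi_j}_{L^2(N_i)}\lesssim\eps^2,\qquad\norm{\nabla\tilde\psi_j}_{L^2(N_i)}\lesssim\eps .
\]
For every $v\in H^1(P')$, the identities \eqref{eq:flux} and the estimate \eqref{eq:poincare} give
\begin{equation}\label{eq:gamma}
a(\gamma_i,v)=\omega_i\sqrt{m_i}\,(v_i^1-v_i^0),\qquad\langle\gamma_i,v\rangle=\sqrt{m_i}\,\bar v_i+\Oh(\eps^2)\norm v_1 .
\end{equation}
In particular, $a(\gamma_i,\gamma_i)=\omega_i$ and $a(\gamma_i,\tilde\psi_j)=E_{ji}+\Oh(\eps^4)$. Thus the Gram matrix of our basis of $Y$ is $\mathrm{Id}+\Oh(\eps^2)$, and the matrix of $a$ is $K+\Oh(\eps^2)$. The eigenvalues of $a$ restricted to $Y$ are therefore $\lambda_k(K)+\Oh(\eps^2)$. By the min-max principle, they bound $\lambda_k(P')$ from above.

For the lower bound, let $v\in H^1(P')$ be orthogonal to $Y$ in $L^2$. By \eqref{eq:means} and \eqref{eq:gamma}, and by the eigenvalue equation for $\psi_j$ on $P$,
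\[
|a(\gamma_i,v)-\omega_i\langle\gamma_i,v\rangle|+|a(\tilde\psi_j,v)-\nu_j\langle\tilde\psi_j,v\rangle|\lesssim\eps\norm v_1 .
\]
Hence $|a(u,v)|\lesssim\eps\norm u\norm v_1$ for all $u\in Y$. Orthogonality also shows that $\sqrt{m_i}\,\bar v_i$ and $\int_Pv\psi_j$ are $\Oh(\eps^2)\norm v_1$. Expanding $v$ on $P$ in eigenfunctions, and using \eqref{eq:poincare} on the resonators, we obtain
\[
\norm v^2\le\frac{a(v,v)}{3X}+\Oh(\eps^2)\norm v_1^2 .
\]
It follows that $a(v,v)\ge2X\norm v^2+\frac14\norm v_1^2$. Absorbing the cross term then gives
\[
a(u+v,u+v)\ge a(u,u)-\Oh(\eps^2)\norm u^2+2X\norm v^2 .
\]
The min-max principle now proves 1).

For 2), we use the following quadratic residual bound \cite{Mathias,LiLi}. If the spectra of two real symmetric matrices $K_1$ and $K_2$ are at distance at least $g>0$, then the ordered eigenvalues of
\[
\begin{pmatrix}K_1&F\\F^T&K_2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}K_1&0\\0&K_2\end{pmatrix}
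\]
differ by at most $\norm F_{\mathrm{op}}^2/g$. Take $K_1=K_I$, and let $K_2$ be the complementary principal submatrix of $K$. All off-diagonal entries of $K$ are $\Oh(\eps)$. Hence the eigenvalues of $K_1$ lie in $I$ and those of $K_2$ lie outside it, at distance at least $1/(2X)$ from its endpoints. We may therefore take $g=1/X$, and 2) follows from 1).
\end{proof}

\end{document}
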